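\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[mathscr]{euscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\mf}{\mathfrak}
\newcommand{\be}{\mathbf e}
\newcommand{\id}{\mathrm{id}}

\title[An open set of drifts with no zero-noise limit]{From self-correcting flows to parabolic equations: an open set of drifts with no zero-noise limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ms L_\epsilon=\mathsf b\cdot\nabla+\epsilon\sum\mathsf a_{ij}\partial_i\partial_j$ be an elliptic operator with periodic coefficients, and let $u_\epsilon$ solve $\partial_tu_\epsilon=\ms L_\epsilon u_\epsilon$, $u_\epsilon(0,\cdot)=u_0$. In every dimension $d\ge25$ we construct a non-empty $C^r$-open set of drifts $\mathsf b$ and a smooth $u_0$ such that, for every diffusion matrix $\mathsf a$, almost every $x$ and every time-scale $\theta_\epsilon\ge\epsilon^{-2}$, the quantity $u_\epsilon(\theta_\epsilon,x)$ has no limit as $\epsilon\to0$. The stationary measures diverge as well. The existence of a zero-noise limit is therefore not a dense property of smooth flows.

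The proof is based on a flow which simulates a rescaled copy of itself and cancels, in that copy, the effect of any small smooth perturbation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathsf b$ be a vector field and $\mathsf a$ a smooth field of symmetric positive definite matrices on the torus $\bb T^d$. We study, as $\epsilon\to0$, the problem
\begin{equation}\label{pde}
\partial_tu_\epsilon=\ms L_\epsilon u_\epsilon,\quad u_\epsilon(0,\cdot)=u_0,
\qquad \ms L_\epsilon:=\mathsf b\cdot\nabla+\epsilon\sum_{i,j}\mathsf a_{ij}\,\partial_i\partial_j ,
\end{equation}
and the stationary probability measure $\mu_\epsilon$ of $\ms L_\epsilon$.

For $d=1$, Landim and Maura \cite{LM} computed the limit of $u_\epsilon$ on each scale of a finite hierarchy and between the scales. They only require the zeros of $\mathsf b$ to be non-degenerate, and do not use the stationary measure. In higher dimension the corresponding theorem is known when $\mu_\epsilon$ is a Gibbs measure \cite{LLS}. Recent work treats non-Gibbsian double wells \cite{N} and slowly varying drifts \cite{LL}. If the flow has finitely many recurrent classes and the stable ones are uniquely ergodic, the theory of Freidlin and Wentzell provides, generically, a metastable distribution on all but finitely many exponential scales \cite{FW,F}.

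These results raise the question whether such limits exist for a \emph{typical} drift in any dimension. For $t=\infty$ this is Kolmogorov's proposal to select the relevant invariant measure of a flow as $\lim\mu_\epsilon$. It succeeds for hyperbolic attractors and in many other cases \cite{Ki,CY}, and stochastic stability is part of Palis' programme for a dense set of systems \cite{Pa}.

We prove that the answer is negative. For \emph{every} drift in a non-empty open set, and for every $\mathsf a$, the solution of \eqref{pde} oscillates with $\epsilon$ on all time-scales longer than $\epsilon^{-2}$, and so does $\mu_\epsilon$.

Divergence of equilibrium states is known for specially designed lattice models at zero temperature \cite{ER,CH} and for noisy cellular automata \cite{MS}. Exit laws through an unstable cycle also oscillate \cite{Day}. In deterministic dynamics, wild behaviour is known on dense or residual subsets of open sets \cite{KS,Be}. We know of no earlier open set of flows for which $\mu_\epsilon$ diverges.

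\subsection*{Self-correcting flows}
The diffusion visits two regions in turn. In each of them the flow simulates a slower and smaller copy of itself, which does the same, and so on. The noise destroys this hierarchy at a depth of order $\log\log\epsilon^{-1}$, and the time spent in the region is exponential in that depth. The regions are tuned so that each is the deeper one for infinitely many ranges of $\epsilon$.

Two obstacles have to be overcome. First, a perturbation of $\mathsf b$ is far larger than the deep copies, so each level has to cancel the errors it passes to the next one. Second, one attracting periodic orbit, however small its basin, could carry all the mass of $\mu_\epsilon$. We therefore have to control all orbits, including those which start from corrupted data.

Several ideas are borrowed. Reliability through self-simulation is due to G\'acs \cite{Ga}; see also \cite{DRS}. Computation by smooth maps goes back to Moore \cite{Mo}. Cancelling a systematic error by repeating it in different frames is the principle of dynamically corrected quantum gates \cite{KV}. We also use the shears and overshears of Anders\'en and Lempert \cite{AL} and plugs in the sense of Wilson \cite{Wi}. The competition between two regions is modelled on Bowen's example \cite{Ta}.

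Section \ref{s2} contains the statements, and Section \ref{s3} their probabilistic form. The self-simulating system is built in Section \ref{s4} and analysed in Sections \ref{s5} and \ref{s6}. In Section \ref{s7} we define the drift and estimate exit times, and in Section \ref{s8} we return to \eqref{pde}. The algebra behind the error correction is in the appendix.

\section{Notation and Results}\label{s2}

\begin{theorem}\label{mt1}
There is an integer $r$ such that, for each $d\ge25$, there exist a $C^r$-neighbourhood $\ms U$ of a smooth vector field on $\bb T^d$, a smooth $u_0\colon\bb T^d\to[0,1]$ and two sequences $\epsilon_k^\pm\to0$ with the following property. Let $\mathsf b\in\ms U$, and let $\mathsf a$ be smooth and positive definite. Then, for every $x$ in an open set of full Lebesgue measure and all large $k$,
\[
\inf_{t\ge(\epsilon_k^+)^{-2}}u_{\epsilon_k^+}(t,x)\ge\frac9{10},\qquad
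\sup_{t\ge(\epsilon_k^-)^{-2}}u_{\epsilon_k^-}(t,x)\le\frac1{10}.
\]
\end{theorem}

Letting $t\to\infty$ gives the next result.

\begin{corollary}
For all $\mathsf b\in\ms U$ and all $\mathsf a$, the measures $\mu_\epsilon$ do not converge as $\epsilon\to0$.
\end{corollary}

\begin{remark}
The set $\ms U$ contains an open set of trigonometric polynomials of some fixed degree. Hence convergence is neither generic nor almost sure, even among analytic drifts. We have not optimised $d$ or $r$, and we claim nothing in low dimension or in the $C^1$ topology.
\end{remark}

\subsection*{The hierarchical structure}
Let $P=10^4$. For $\lambda=(\lambda_0,\dots,\lambda_{P-1})\in(0,1)^P$ put $\lambda_P=\lambda_0^2$ and
\[
\lambda^+=(\lambda_1,\dots,\lambda_P),\qquad \omega=\lambda_0\cdots\lambda_{P-1},\qquad \sigma=\omega^{100},\qquad \nu=\lambda_1/\lambda_0 .
\]
We always assume that $\lambda_0$ is small and that
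\begin{equation}\label{reg}
1+\frac1{10P}\le\frac{\log\lambda_{p+1}}{\log\lambda_p}\le1+\frac2P,\qquad0\le p<P .
\end{equation}
Thus $\lambda_0^{2P}\le\omega\le\lambda_0^P$. The construction depends on a large integer $m$. Set
\[
M=10Pm,\qquad K=200P^2M,\qquad r=K+1,\qquad\text{so that}\quad\nu^K\le\omega^{10M}.
\]
\emph{In an exponent, $C$ denotes a constant independent of $m$}, and $m$ is chosen much larger than all these constants. Constants implied by $O(\cdot)$ may depend on $m$ and on the machine below, but not on $\lambda$. Vectors carry the maximum norm.

Call the coordinates $x_1,\dots,x_9$ of $\bb R^{11}$ \emph{ordinary} and $x_{10},x_{11}$ \emph{marks}. Let $I=\{7,8,9\}$, and let $D$ be an integer fixed in the appendix. The \emph{gates} are the identity, the following maps, and their inverses:
\begin{itemize}
\item $x_i\mapsto x_i+1$, $x_i\mapsto2x_i$, $x_i\mapsto Dx_i$ and, for ordinary $i$, $x_i\mapsto-x_i$;
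\item $x_i\mapsto x_i+x_k$, where $i\ne k$ are not both marks (a \emph{write} if $i$ is a mark, a \emph{copy} if $k$ is);
\item $x_i\mapsto x_i+x_kx_l$, where $i,k,l$ are distinct and ordinary;
\item the \emph{zooms} $x_i\mapsto\lambda_px_i$, $p<P$, and the map $N\colon x_2\mapsto x_2(1+\lambda_0x_1)$.
\end{itemize}

A \emph{machine} consists of a finite directed graph and a table $T$, which assigns a symbol to each $j\in\{0,\dots,L\}^3$. From each node leaves either one edge $e$, labelled by a gate $G_e$, or several \emph{reading} edges, labelled by distinct symbols, for which $G_e=\id$. For an edge $e$ let $\hat x_i=\lambda_0x_i$, with two exceptions. If $G_e=N^{\pm1}$, then $\hat x_1=x_1$. If $e$ is a reading edge, then $\hat x_I=x_I-j/\lambda_0$, where $j$ ranges over the triples such that $T(j)$ is the label of $e$. For a large constant $R$ put
\[
U_e=\{|\hat x|\le R\},\qquad
\widehat U_e=\{|x|\le\omega^{-1},\ |\hat x_i|\le\lambda_0^{-1/2}\text{ for the exceptional }i\}.
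\]
For a reading edge these are disjoint unions over $j$.

Let $B$ be the unit ball of an auxiliary space. A \emph{$\lambda$-perturbation} is a family
\[
f_e(x,z)=\big(G_e(x+v_e(x,z)),\ \zeta_e(x,z)\big),\qquad(x,z)\in U_e\times B,
\]
with $v_e=v_e^1(x)+v_e^2(x)+v_e^3(x)+v_e^4(x,z)$, where, in the variables $(\hat x,z)$:
\begin{enumerate}
\item $v_e^1$ is a polynomial in $(j,\hat x)$ of degree at most $2K$, with coefficients bounded by $\omega^{4M}$;
\item $v^2_e=0$ unless $e$ is a reading edge; for each $j$ it is a polynomial in $\hat x$ of degree at most $K$, with coefficients bounded by $\omega^{5M}$;
\item $\|v^3_e\|_{C^r}\le\omega^{6M}$, $\|v^4_e\|_{C^r}\le1$, $v^4_e(\cdot,0)=0$, and $\|\zeta_e\|_{C^r}\le\omega^{8M}$.
\end{enumerate}
Orbits and pseudo-orbits follow the edges of the graph. Primes refer to the next level.

\begin{theorem}\label{mt2}
There exist a machine with a distinguished node $0$ and an integer $Q\ge100$ with the following property. To each $\lambda$-perturbation $f$ correspond $\lambda'$, with $|\log(\lambda'_p/\lambda_p^+)|\le\omega^M$, a $\lambda'$-perturbation $f'$, and a chart $H_s$ for each node $s$, such that:
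\begin{enumerate}
\item[(a)] If $e$ goes from $s$ to $s^+$ and $w\in U'_e\times B$, the orbit of $H_s(w)$ from node $0$ is at node $0$ and at the point $H_{s^+}(f'_e(w))$ after $Q$ steps.
\item[(b)] $H_s=\Gamma_s\circ\Delta$, where $\mathrm{Lip}(\Gamma_s-\id)\le\omega^{3M}$ and $\Delta$ is diagonal with entries in $[\omega^{m+C},1]$, the first one being at most $\omega^m$.
\item[(c)] Replace the maps $f_e$, at each of the $Q$ steps, by maps at $C^1$-distance at most $\gamma\le\omega^{7m/5}$. Then $f'_e$ changes by at most $\omega^{-m-C}\gamma$ in $C^1$. For $\delta\le\gamma$, $\delta$-pseudo-orbits of these maps induce $\omega^{-m-C}\delta$-pseudo-orbits.
\item[(d)] An $\omega^{7m/5}$-pseudo-orbit which starts at node $0$ with $|(x,z)|\le\omega^{m/4}$ reaches node $0$ at a point $H_0(w)$, $|w|\le\omega^{m/3}$, within $Q$ steps and without leaving the sets $U_e\times B$.
\end{enumerate}
\end{theorem}

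To control all orbits we need a weaker notion. A \emph{$\delta$-run} is a path $(e_t)$ in the graph with points $x_t\in\widehat U_{e_t}$ such that
\[
|x_{t+1}-G_{e_t}(x_t+k_t)-\tilde k_t|\le\delta .
\]
The \emph{kicks} $k_t,\tilde k_t$ affect only the marks, are non-negative, and vanish if $x_t\in U_{e_t}$. The \emph{interior} of a run is obtained by deleting its first and last $10Q$ steps.

\begin{theorem}\label{mt3}
Let $\delta\le\omega^{7m/5}$. In the interior of a $\delta$-run, $x_t\in U_{e_t}$. Moreover, every $Q$ steps the run is at node $0$, at the $x$-component of a point $H_s(x',\cdot)$, and these points $x'$ form an $\omega^{-m-C}(\delta+\omega^{4M})$-run for $\lambda'$.
\end{theorem}

\section{Sketch of the proof}\label{s3}

Let $X_\epsilon$ be the diffusion generated by $\ms L_\epsilon$, so that $u_\epsilon(t,x)=\bb E_x[u_0(X_\epsilon(t))]$. Theorem \ref{mt1} will follow from an estimate on occupation times.

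\begin{theorem}\label{mt4}
Let $d\ge25$. There exist a solid torus $V\subset\bb T^d$, disjoint compact sets $\ms E_\pm\subset V$, a $C^r$-neighbourhood $\ms U$ of a smooth field, sequences $\epsilon_k^\pm\to0$, and times $T_k^\pm$ bounded by a power of $\log(1/\epsilon_k^\pm)$, such that the following holds for all $\mathsf b\in\ms U$ and all $\mathsf a$. The field $\mathsf b$ points strictly into $V$, the basin of $V$ is open and has full measure, and
\[
\lim_{k\to\infty}\ \sup_{x\in V}\ \bb P_x\Big[\int_0^{T^\pm_k}\mathbf 1\{X_{\epsilon_k^\pm}(t)\notin\ms E_\pm\}\,dt>\frac{T_k^\pm}{20}\Big]=0 .
\]
\end{theorem}

The return map of the flow in $\ms E_\pm$ is a perturbation of the machine, so Theorem \ref{mt2} can be iterated for ever. One step at level $n$ lasts $Q^n$ revolutions, and the noise at that level has size about $\sqrt\epsilon\prod_{k<n}\omega_k^{-m}$. By part (d), a trajectory entering $\ms E_\pm$ starts all the levels at which this quantity is small. By Theorem \ref{mt3}, it cannot stay much longer without running the first level at which the noise matters, which is very unlikely. The sequences $(\omega_k)$ of the two regions are different.

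\section{The machine}\label{s4}

\subsection*{Letters}
An integer $n$ is \emph{stored} in an ordinary coordinate if $x_i=n/\lambda_0+\xi_i$ with $|\xi_i|\le\lambda_0^{-1/2}$. We call $\xi_i$ the \emph{offset}. For unused coordinates and for marks, $\xi_i=x_i$. The table will take the values $\mathtt{zero}$ and $\mathtt{top}$ only at $(0,0,0)$ and $(L,0,0)$, respectively, and the value $\mathtt{halt}$ at $(n,0,0)$ for $0<n<L$.

Permutations of ordinary coordinates and translations by $\pm1/\lambda_0$ are products of gates. Hence a machine can read any three ordinary coordinates, and can \emph{verify} that unused coordinates contain the integer $0$: we provide no edge for another outcome. With two unused coordinates it can test whether a stored integer is $0$ or $L$. It \emph{transfers} an integer from $i$ to an unused coordinate $k$ by three loops:
\begin{itemize}
\item decrease $i$ and increase $k$ until $i$ contains $0$;
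\item increase both until $k$ contains $L$;
\item decrease both until $i$ contains $0$.
\end{itemize}
The first loop is padded to run at half speed. The duration is then independent of the integer.

At node $0$ the coordinates $4,5,6$ store an \emph{address} $\alpha\in\bb Z^3$. We call its first entry the time and the other two the lane, and denote the basis by $\be_0,\be_1,\be_2$. The machine reads $T(\alpha)$. The symbols $\mathtt{halt}$ and $\mathtt{top}$ have no edge. Any other symbol names a \emph{letter}, which is executed before returning to node $0$. There are four kinds.
\begin{itemize}
\item A \emph{move} adds $\be_0$, $\be_0\pm\be_1$, $\be_0\pm\be_2$ or $-\be_0$ to the address. The symbol $\mathtt{zero}$ acts as the move $\be_0+\be_1$.
\item A \emph{gate letter} applies a gate to the offset and adds $\be_0$. It verifies the unused coordinates, transfers the integers out of the (at most three) coordinates involved, applies the gate, verifies again, and transfers the integers back.
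\item A \emph{starred gate letter} first multiplies $x_I$ by $\nu/\sigma$ and regards the result as three further stored integers $j$. It then acts as a gate letter, and finally undoes the multiplication. It thus applies its gate to the \emph{starred offset} $\xi^*$, where $\xi^*_I=(\nu/\sigma)\xi_I-j/\lambda_0$ and $\xi^*_i=\xi_i$ for $i\notin I$.
\item The \emph{branch letter} performs the same multiplication, reads $j$, undoes the multiplication, and adds $\be_0+o\,\be_1$, where $o\ge1$ is the number of the symbol $T(j)$.
\end{itemize}
At most seven coordinates are in use during a transfer, so two are available for the tests. With idle transfers and identity gates we give all letters the same duration and a common last edge $e_*$, labelled by the identity. This defines the graph. \emph{It does not depend on $T$ or $L$.}

The \emph{ordinary alphabet} consists of the moves and the gate letters. For a given $j$, the \emph{starred alphabet} consists of the moves, the starred gate letters and the branch letter, acting on $\xi^*$. When the alphabet is clear we omit the star. The \emph{value} of a word is the composition of its gates. The construction gives the following property, for $R\ge10L$.

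\smallskip\noindent
{\bf (L)} Along a $\delta$-run, each letter acts on the address and the offset as described, up to kicks and an error $O(\omega^{-C}\delta)$. If the offset and its image under the gate are at most $R/2$, the run stays in the sets $U_e$ during the letter.

\subsection*{Correctors}
Fix an alphabet. An \emph{error} $v$ assigns to each letter $u$ a polynomial vector field $v_u(\alpha,\xi)$, of degree bounded in terms of $K$ and $M$. It describes the perturbed gate $G_u\circ(\id+v_u)$, or $(\id+v_u)\circ G_u$ if $G_u$ is an inverse zoom. To first order, a word $w=u_1\cdots u_n$ has the error
\[
E_w(v)=\sum_th_t^*v_{u_t}(\alpha_t),\qquad h^*v:=(Dh)^{-1}\,v\circ h .
\]
Here $\alpha_t$ is the address of $u_t$, and the \emph{frame} $h_t$ is the value of $u_1\cdots u_{t-1}$ (of $u_1\cdots u_t$ for an inverse zoom).

Given a polynomial field $Y(\alpha,\xi)$ and $\theta\in\bb R^P$, the \emph{trivial} error $v^{Y,\theta}$ is the first-order effect of two changes: conjugating by $\id+Y(\alpha,\cdot)$ at each address $\alpha$, and replacing $\lambda_p$ by $\tilde\lambda_p=\lambda_p(1+\theta_p)$. The trivial error of a word depends only on its value and its end addresses.

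A composition $h$ of gates is \emph{tame} if the entries of $h$ and of $\sigma^2(Dh)^{-1}$ lie in $\bb Z[1/D][\xi][[\lambda]]$. The next result is proved in the appendix.

\begin{proposition}\label{corr}
There are integers $D,k_0$ and, for each alphabet, a linear map $v\mapsto(Y,\theta)$ of norm $O(\omega^{-C})$ with the following property. Put $\bar v=v-v^{Y,\theta}$. Fix finitely many letters $u_i$, addresses $\alpha_i$, tame maps $h_i$ and signs $\varepsilon_i$, and an address $\alpha$. For every large even $n$ there is a word $w$ of length $n$, independent of $v$ and $\lambda$, such that:
\begin{enumerate}
\item[(i)] Its value is the identity. It goes from $\alpha$ to $\alpha-k_0\be_1$ through distinct addresses of the prism $\alpha+[0,\infty)\times[-k_0,k_0]^2$. A branch letter of $w$ with a wrong outcome leads to an unused address of this prism.
\item[(ii)] For bounded $\xi$,
$E_w(\bar v)+\sum_i\varepsilon_i\,h_i^*\bar v_{u_i}(\alpha_i)=O\big(\omega^{-C}(|\xi|^{K+1}+\omega^{10M})\|v\|\big)$.
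\item[(iii)] On bounded sets, its frames $h$ and their derivatives are $O(1)$, while $(Dh)^{-1}$ and its derivatives are $O(\omega^{-C})$.
\item[(iv)] Along a $\delta$-run, $w$ decreases each mark by at most $O(\sigma\omega^{-1}+\omega^{-C}\delta)$.
\end{enumerate}
\end{proposition}

We call $w$ a \emph{corrector}. Let $h_w$ be its frame in a longer word. It can \emph{serve} any letter of that word whose frame is $h\circ h_w$ with $h$ tame: we include the letter in the list, with the sign $+$.

\subsection*{Tests}
Let $u$ be an ordinary offset, and choose three other ordinary coordinates. Write $S_{kl}(g)$ for $\xi_k\mapsto\xi_k+g\xi_l$. The commutator of $S_{kh}(g)$ and $S_{hl}(g')$ is $S_{kl}(gg')$. Iterating this, and taking a last commutator with a unit translation, we get for $n=1,2,4,\dots$ a word $w_n$ which adds $u^n$ to $\xi_k$. Its frames preserve $u$, are affine in the other variables, and have degree at most $Cn$ in $u$.

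The \emph{penalty word} executes $w_n$ and its inverse for $n=1,2,4,\dots,2^K$. It then executes $w_{2^K}$, adds $\xi_k$ to a mark, undoes $w_{2^K}$, and subtracts $\xi_k$ from the mark. Its value adds $u^{2^K}$ to that mark.

To \emph{test} an ordinary coordinate $i$ we operate on $u=\xi_i$. To test mark $10$ we add $\xi_{10}$ to $\xi_3$, operate on $u=\xi_3$, and subtract $\xi_{10}$ again. Mark $11$ is tested in the same way through $\xi_2$. There are two operations.
\begin{itemize}
\item The \emph{coarse test} multiplies $u$ by $\sigma^{-1/2}$ and then by $\sigma^{1/2}$.
\item The \emph{fine test} multiplies $u$ by $\nu\lambda_1/\sigma$, or by $\nu/\sigma$ if $i$ is exceptional for the edge being simulated. It executes the penalty word, then a corrector, and undoes the multiplication. The penalty goes to mark $11$ if $i=10$, and to mark $10$ otherwise.
\end{itemize}
Each of these multiplications is a string of zooms or a string of inverse zooms. A \emph{ladder} is a corrector followed by $m$ repetitions of ``multiply $\xi_1$ by $\omega$, then execute a corrector''.

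\subsection*{The program}
Each node $s$ receives an address $\alpha_s$, its \emph{checkpoint}. There the offset $\xi=\Theta x'$, with $\Theta=\sigma\,\mathrm{diag}(\omega^m,1,\dots,1)$, represents the point $x'$ of the next level. If the edge leaving $s$ carries a gate, the \emph{cycle} starting at $\alpha_s$ is the following word.
\begin{enumerate}
\item[(C1)] Multiply $\xi_1$ by $\omega^{-m}$, so that $\xi=\sigma x'$.
\item[(C2)] Perform the coarse tests of $1,\dots,11$.
\item[(C3)] Perform the fine tests of $1,\dots,11$. For ordinary $i$ the tested value is $u=\nu\hat x'_i$.
\item[(C4)] Execute a ladder, and multiply $\xi_1$ by $\omega^{-m}$.
\item[(C5)] Apply the gate, with parameters $\lambda^+$, to $x'=\xi/\sigma$.
\item[(C6)] Execute a ladder, and go to the checkpoint of the next node.
\end{enumerate}
In (C5), linear gates and zooms are applied directly, and a write is preceded by a coarse test of its source. Translation by $\sigma$ is the commutator of a unit translation of an ordinary $\xi_k$ with $S_{ik}(\sigma)$. The latter consists of multiplying $\xi_k$ by $\sigma$, applying $S_{ik}(1)$, and undoing the multiplication. The quadratic gate is conjugated by the multiplication of its target by $\sigma$. The gate $N^{\pm1}$ is conjugated by the multiplication of $\xi_1$ by $\nu/\sigma$.

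Every letter outside the correctors is served by one corrector. In comparing frames we disregard the penalties. The corrector of the fine test of $i$ serves all tests of $i$ and, for $i=1$, the word for $N^{\pm1}$. Each letter of (C1), (C4) and (C6) is served by the ladder corrector with the next larger scale of $\xi_1$. The remaining letters of (C5) are served by the first corrector of (C4) or of (C6).

If $s$ is a reading node, the cycle consists of (C1), a starred section, and (C6). The starred section begins with the branch letter. An outcome which labels no edge of $s$ leads to $\mathtt{halt}$. Each other outcome has its own continuation: multiply $\xi^*_I$ by $\sigma/\nu$, perform (C2) and (C3), undo the multiplication, and execute one more corrector. That corrector serves the remaining letters of the section.

To match the two alphabets, fix a path $\pi$ of moves with the same end addresses as the starred section. It is never executed. Its letters are listed with the sign $-$ in the last starred corrector, and are served in (C6), as are those of (C1).

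The \emph{initial word} starts at the address $0$, multiplies all offsets by $\omega^{2m}$, and goes to $\alpha_0$.

Finally we place these words in $\bb Z^3$. All checkpoints have the same time coordinate. The prisms are disjoint and lie in a half-space of large times. Since there are three dimensions, we can insert moves so that the remaining letters occupy disjoint paths, which merge only on their way into checkpoints. The cycles use addresses with positive entries, and the program meets the time axis only at $0$. Each cycle has even length, because each letter changes the time by $\pm1$. We choose the lengths of the correctors so that all cycles have the same length, greater than that of the initial word.

Take $L$ larger than all the entries of the addresses used. Let $T(\alpha)$ be the letter at $\alpha$, and $\mathtt{halt}$ wherever no value has been prescribed. All cycles take the same number $Q$ of steps. Take $R\ge10L$ so large that correctors and penalty words started from $|\xi|\le2$ keep $|\xi|\le R/4$.

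\section{Proof of Theorem \ref{mt2}}\label{s5}

Fix an edge of the next level, and $j$ if it is a reading edge. Put $y=\nu\hat x'$, so that $|y|=O(\nu)$. Let $h_t(y)$, $0\le t\le Q$, be the position of the unperturbed machine after $t$ steps of the cycle. By construction and by (iii),
\begin{equation}\label{frames}
D^kh_t=O(1)\quad(1\le k\le r+1),\qquad \|(Dh_t)^{-1}\|_{C^r}=O(\omega^{-m-C}).
\end{equation}
Here the factor $\omega^{-m}$ comes only from the linear scaling of $\xi_1$. The penalties and their derivatives are $O(\omega^{10M})$, and every corrector starts from an offset $O(\nu)$.

\smallskip\noindent{\bf Step 1: Linearisation.}
Suppose first that $z=O(\omega^{8M})$ initially. Then this holds throughout the cycle. In the variable $y$, the error of the cycle is
\begin{equation}\label{lin}
\sum_th_t^*(v^1_{e_t}+v^2_{e_t}+v^3_{e_t})+O(\omega^{7M}).
\end{equation}
We split the sum into three parts.

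The first part contains all the terms $v^1$, and the terms $v^2$ of the edges which read $j$ or a counter in a transfer of $j$. For fixed $j$, its contribution to each letter is a polynomial in the address and the offset. Indeed, $\hat x$ is affine in these variables and in the counters, and the loops sum polynomials over intervals with affine end points. (For $N^{\pm1}$ we expand in $\lambda_0$ and neglect $O(\omega^{10M})$.) The first part is therefore an error $v$ in the sense of Section \ref{s4}, with $\|v\|=O(\omega^{4M-C})$. In the ordinary alphabet it is the same for all cycles.

By (ii), a starred section has the same error as its path $\pi$, up to $O(\omega^{10M})$. Their errors $E(\bar v)$ agree by our choice of signs. Their trivial errors agree because the values and end addresses do. After replacing the section by $\pi$, (ii) shows that the first part is the error $v^{Y,\theta}$ of the ordinary alphabet, up to $O(\omega^{10M})$. We remove it by setting $\lambda'=\tilde\lambda^+$ and
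\[
H_s(x',z')=\big(x,\ \zeta_{e_*}(x,0)+\rho z'\big),\qquad
x=\alpha_s/\lambda_0+\big(\id+Y(\alpha_s,\cdot)\big)(\tilde\Theta x').
\]
Here $\alpha_s$ is placed in the coordinates $4,5,6$, the matrix $\tilde\Theta$ is built from $\tilde\lambda$, and $\rho=\omega^{m+C_1}$ with $C_1$ much larger than the constant in \eqref{frames}. Assertion (b) follows, and (a) defines $f'$.

The second part contains the other terms $v^2$. The edges concerned, and the integers they read, do not depend on $j$ once $T(j)$ is given. These terms depend on $j$ only through $\hat x$. Take their Taylor polynomials of degree $K$ in $y$ within the starred section, and in $\sigma x'$ in the rest of a reading cycle. In a gate cycle take them in $y$. We obtain a polynomial $v'^1$ in $(j,\hat x')$ of degree at most $2K$ and size $O(\omega^{5M-m-C})$.

The third part contains the terms $v^3$. Its Taylor polynomial of degree $K$ in $y$ has size $O(\omega^{6M-m-C})$. It is $v'^2$ for a reading edge, and is added to $v'^1$ otherwise.

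The Taylor remainders are $O(\nu^K)$. What is left, $v'^3$, is therefore $O(\omega^{7M-C})$ in the uniform norm.

\smallskip\noindent{\bf Step 2: Derivatives.}
Write each step in the variables $(h_t^{-1}(x),\nu z/\rho)$. Since $v^4(\cdot,0)=0$, it differs from $(y,z)\mapsto(y,0)$ by $O(\rho\,\omega^{-m-C})$ in $C^{r-1}$. Its derivatives of order $r$ are $O(\omega^{-m-C})$. The same bounds hold for the composition, because the derivatives of top order enter linearly.

In the variables $(\hat x',z')$, derivatives of order $r$ gain the factor $\nu^r\le\omega^{10M}$. By interpolation, $\|v'^3\|_{C^r}=O(\omega^{7M-C})$. Likewise $v'^4:=v'(x',z')-v'(x',0)$ has $C^r$ norm less than $1$.

The last edge is $e_*$. If $(x,z)$ is the point before it, then
\[
\rho\,\zeta'=\zeta_{e_*}(x,z)-\zeta_{e_*}(x+v_{e_*},0)=O(\omega^{12M}).
\]
Interpolating again, $\|\zeta'\|_{C^r}=O(\omega^{9M})$. Since $\omega'\ge\omega^{1.01}$, $f'$ is a $\lambda'$-perturbation.

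\smallskip\noindent{\bf Step 3: Assertions (c) and (d).}
In the variables of Step 2, the $Q$ maps have bounded $C^2$ norms. By \eqref{frames}, a change of size $\gamma$ in $C^1$, or a jump of size $\delta$, is multiplied by at most $\omega^{-m-C}$ in these variables. This gives (c).

The initial word only contracts offsets. It ends at $\alpha_0$ with $|\xi|=O(\omega^{7m/5-C})$ and $|z|=O(\omega^{7m/5})$. Applying $H_0^{-1}$ gives (d). \qed

\section{Proof of Theorem \ref{mt3}}\label{s6}

Each loop of the graph ends after at most $L+1$ iterations. By (i), the program has no closed path avoiding the checkpoints, whatever the outcomes of the branch letters. Hence a run reaches a checkpoint within $3Q$ steps, and then executes cycles. We do not know yet that its offsets are small. Note, however, that kicks never affect ordinary coordinates and never decrease marks.

\begin{lemma}\label{l61}
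Let $\delta\le\omega^{m/3}$, and consider a cycle of a $\delta$-run which is preceded and followed by complete cycles. All offsets are $O(\omega^{40})$ during {\rm(C1)} and at the end of {\rm(C2)}. The marks are $O(\omega^{40})$ outside correctors and penalty words. In each fine test, $|u|\le1$.
\end{lemma}

\begin{proof}
Consider first a penalty word. We claim that $|u|^n\le3\omega^{-1}$ for $n=1,2,\dots,2^K$. If this holds for $n/2$, the frames of $w_n$ and their inverses have derivatives $O(\omega^{-C})$. So $w_n$ adds $u^n+O(\omega^{-C}\delta)$ to a coordinate which remains in $[-\omega^{-1},\omega^{-1}]$, and the claim follows. Therefore the penalty word adds at least $u^{2^K}-O(\omega^{-C}\delta)$ to its mark.

In a coarse test the tested value is $O(\sigma^{1/2}\omega^{-1})=O(\omega^{49})$. Comparing the tests of $3$ and $10$, and those of $2$ and $11$, each mark is $O(\omega^{49})$ at one time in each cycle.

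Between two such times a mark changes in only three ways. It increases through kicks and penalties. It decreases by $O(\omega^{49})$ in a corrector, by (iv), or in (C5), where the source of a write has just been tested. It is multiplied at most once, in (C5), by a factor in $[\lambda_0^2,\lambda_0^{-2}]$. Hence the marks, the penalties and the kicks in (C1), (C2) are all $O(\omega^{40})$. In particular $|u|\le1$ in each fine test.

The bounds on the ordinary offsets follow from their coarse tests. The test of a mark changes $\xi_2$ or $\xi_3$ only by the kicks received meanwhile. In a reading cycle, the unstarred $\xi_I$ is bounded by the branch letter.
\end{proof}

Now let $\delta\le\omega^{7m/5}$. By the lemma and (L), the first fine test stays in the sets $U_e$. It receives no kicks, and by (iii) it has its exact value up to $O(\omega^{-C}\delta)$. By induction the same holds for the other fine tests and for the rest of the cycle, with errors $O(\omega^{-m-C}\delta)$. In a reading cycle the fine tests give $|\xi_I^*|\le2$ at the branch letter, so the beginning of the starred section also stays in the sets $U_e$.

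Only (C2) remains. At its fine test, each tested offset is $O(\sigma\lambda_0^{-3/2})$. We repeat the monotonicity argument between consecutive fine tests of a mark. The correctors are now accurate, and (C5) subtracts $O(\sigma\lambda_0^{-3/2})$ at most. So the marks and the kicks are $O(\sigma\lambda_0^{-4})$, and so are the ordinary offsets at the beginning of (C2). Thus (C2) stays in the sets $U_e$ too.

At a checkpoint let $x'=\Theta^{-1}\xi$. We have shown that $|x'|=O(\lambda_0^{-4})$, and that $|\hat x_i'|\le2/\nu$ for exceptional $i$. Hence $x'\in\widehat U'_e$. The next checkpoint carries $G'_e(x'+k)$, up to $O(\omega^{-m-C}\delta)$, where $k\ge0$ is the sum of the penalties divided by $\sigma$. If $x'\in U'_e$, then $k=O(\omega^{9M})$, and we count it as part of the error. Finally, using $H_s$ and $\lambda'$ instead of $\Theta$ and $\lambda^+$ costs $O(\omega^{4M-m-C})$. \qed

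\section{Proof of Theorem \ref{mt4}}\label{s7}

\subsection*{Two sequences of scales}
Let $g_\pm(t)=2^t(1\pm10^{-3}\sin2\pi t)$, and $S_n^\pm=S\,g_\pm(n/P)$ with $S$ large. Define
\[
\log(1/\lambda_n^\pm)=S^\pm_{n+2}-2S^\pm_{n+1}+S^\pm_n .
\]
Then $\lambda_{n+P}=\lambda_n^2$. Since $g_\pm''>0$ and $1/7<g_\pm'''/g_\pm''<3/2$, each vector $(\lambda_n,\dots,\lambda_{n+P-1})$ satisfies \eqref{reg} with a uniform margin. Its product $\omega_n$ satisfies
\begin{equation}\label{sums}
\prod_{k<n}\omega_k=e^{-(S_n-S_0)},\qquad
\omega_n^{2P}\le\prod_{k<n}\omega_k\le\omega_n^{P},
\end{equation}
the last inequality for large $n$.

When Theorem \ref{mt2} is iterated, the relative changes of the numbers $\log\lambda_n$ are summable, and their sum tends to $0$ as $S\to\infty$. We fix $S$ so large that \eqref{reg} persists and that the relative changes are below $M^{-2}$. They then only affect the constants $C$ below.

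\subsection*{The drift}
Fix a sign. Number the nodes by integers, and let $y=(\varsigma,x)\in\bb R^{12}$. We call $h=x_{10}$ the height. Let $\mathbf U$ be the union of the sets $\{|\varsigma-s|\le1/4\}\times U_e$, over all edges $e\colon s\to s^+$. Define $\widehat{\mathbf U}$ in the same way with $1/3$ and $\widehat U_e$.

For large $A$, choose a smooth $F_0\colon\bb R^{12}\to(-A,A)^{12}$ which equals $(s^+,G_ex)$ on the pieces of $\widehat{\mathbf U}\subset(-A,A)^{12}$ and vanishes for $h\le-A$. Obtain $F$ by adding to its height component a smooth $\psi$ with values in $[0,9A]$. We require $\psi=0$ on $\mathbf U$ and on $\{h\le-3A\}$, and $\psi=9A$ on $\{h\ge-2A\}\setminus\widehat{\mathbf U}$.

Let $\beta_1,\beta_2,\beta_3\ge0$ be bump functions with consecutive disjoint supports in $(1/10,1)$. Let $X$ be the field
\[
\dot\vartheta=1,\qquad\dot z=k\beta_1(\vartheta)(F(y)-z)-k\beta_3(\vartheta)z,\qquad\dot y=k\beta_2(\vartheta)(z-y)
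\]
on $\bb T\times\bb R^{24}$. If $d>25$, we append coordinates to $z$ which are only contracted. As $k\to\infty$, the return map to $\{\vartheta=0\}$ converges to $(F(y),0)$ in $C^r$ on compact sets. Fix $k$ large.

The \emph{core} is the set $\{|y|,|z|\le11A,\ |h|\le4A\}$. Let $\chi$ be a cutoff equal to $1$ on the core and to $0$ outside its $1/100$-neighbourhood. The \emph{plug} is the field $\chi X+(1-\chi)\partial_h$ on $\{|h|\le5A\}$. It has two properties.

First, an orbit which stays in the plug for all $t\in\bb R$ lies in the interior of the core, with $-A\le h\le2A$. Indeed, $\int\chi\,dt$ diverges in both time directions, since otherwise $h$ would be unbounded. The relaxations then force $|z|\le10A$, $h\ge-A$, and the other coordinates of $y$ into $[-A,A]$. If $h$ exceeded $2A$, it would do so throughout a passage of $\vartheta$ over the support of $\beta_1$. The height component of $z$ would then exceed $7A$, and the orbit would rise and leave.

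Second, some orbit entering from below reaches $\{\vartheta=0\}$ very close to $(y,z)=0$. It suffices to follow the $h$-axis and to enter the core at the angle $1/20$.

Embed the variables other than $h$, restricted to a large box times $\bb T$, in a ball $B^{d-1}$. In $V=B^{d-1}\times(\bb R/40A\bb Z)$ place the two plugs in the slabs $\ms E_+=\{|h|\le5A\}$ and $\ms E_-=\{|h-20A|\le5A\}$. Between the slabs let $\dot h=1$, and contract $B^{d-1}$ into a tiny neighbourhood of the entering orbit of the next plug. Add a small inward component near $\partial V$.

Embed $V$ in $\bb T^d$. The closure of its complement carries a Morse function which is minimal on the boundary and has no interior local minimum \cite[Theorem 8.1]{Mi}. Extend the field by a descending gradient field of this function. Let $\ms U$ be a small $C^r$-neighbourhood of the result.

For $\mathsf b\in\ms U$, every orbit enters $V$ or converges to a hyperbolic zero which is not a sink. So the basin of $V$ is open and has full measure. In each plug, the return map $f$ of $\mathsf b$ is a perturbation of the machine, with auxiliary variable $(4(\varsigma-s),z)$ and $v^1=v^2=0$. By compactness, the two properties above have the following consequences for any path which is close enough to the flow on each unit time interval.
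\begin{enumerate}
\item[(F1)] During a stay in $\ms E_\pm$, apart from bounded initial and final stretches, the path is in the core. Its successive returns form an $\omega_0^{2M}$-run, the kicks being given by $\psi$. (A return outside $\widehat{\mathbf U}$ would be followed by an exit.)
\item[(F2)] The path leaves a slab only through its top. From there it reaches, in bounded time, node $0$ of the other plug with $|(x,z)|\le\omega_0^{m/4}$.
\end{enumerate}
With probability tending to one, $X_\epsilon$ is such a path up to time $\epsilon^{-1}$, and each revolution takes a time in $[1/2,2]$.

\subsection*{The noise}
Let $W_t$ be the positions of $X_\epsilon$ at the first passages of the lifted angle through successive integers.

\begin{lemma}\label{l71}
There are a positive definite $C^1$ matrix function $\Sigma$ and standard Gaussian vectors $g_t$, each independent of the past, with the following property. With probability tending to one, for all $t\le\epsilon^{-1}$ such that $W_{t-1}$ is in the domain of $f$,
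\[
|W_t-\phi_t(W_{t-1})|\le\epsilon^{0.7},\qquad\phi_t(w):=f(w)+\sqrt\epsilon\,\Sigma(w)g_t,\qquad|g_t|\le\log\epsilon^{-1}.
\]
\end{lemma}

\begin{proof}
Start from $w$, and let $\tau$ be the deterministic return time. We use Gronwall's lemma and the exponential martingale inequality. Outside an event of probability $O(\epsilon^2)$, the process differs from the deterministic orbit by $\sqrt\epsilon\,G_s+O(\epsilon^{0.9})$, where $G$ is the Gaussian solution of the linearised equation. Moreover, the return occurs within $\epsilon^{0.45}$ of $\tau$, and $G$ oscillates by at most $\epsilon^{0.21}$ on that interval.

Hence the return point is $f(w)+\sqrt\epsilon\,\Pi G_\tau+O(\epsilon^{0.71})$, where $\Pi$ is the projection on the section along $\mathsf b$. By ellipticity, $\Pi G_\tau$ has a positive definite covariance $\Sigma(w)^2$. This couples one transition with a standard Gaussian vector, and we iterate the coupling.
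\end{proof}

Fix one plug, call it the \emph{fast} one, and use its scales to define $\epsilon$ by
\begin{equation}\label{eps}
\sqrt\epsilon=\omega_n^{m/2}\prod_{k<n}\omega_k^m ,\qquad n\to\infty.
\end{equation}
Then $Q^n$ is bounded by a power of $\log\epsilon^{-1}$, while $\omega_n$ is at most a positive power of $\epsilon$. By Theorem \ref{mt2}(c), the maps $\phi_t$ induce random maps at each level $k\le n$, at $C^1$-distance at most
\[
\gamma_k=\sqrt\epsilon\,(\log\epsilon)^2\prod_{i<k}\omega_i^{-m-C}
\]
from the deterministic ones. By \eqref{sums}, $\gamma_k\le\omega_k^{3m/2-C}$ for $k<n$ and $\gamma_n\le\omega_n^{m/2-C}$. The error $\epsilon^{0.7}$ becomes at most $\omega_n^{3m}$ at level $n$.

\begin{lemma}\label{l72}
Uniformly in the starting point, the probability of making $50Q^{n+1}$ revolutions in one stay in the fast plug tends to zero.
\end{lemma}

\begin{proof}
By (F1), such a stay gives a run at level $0$. By Theorem \ref{mt3}, its interior lies in the sets $U_e$. It is therefore a pseudo-orbit of the maps $\phi_t$, and so a run with error $\omega_0^{-C}(\gamma_0+\omega_0^{4M})$. Applying Theorem \ref{mt3} with this error gives a run at level $1$. Its interior lies in the sets $U'_e$, where Theorem \ref{mt2}(c) applies. We continue in this way, losing a bounded number of cycles at each level. We arrive at an $\omega_n^{m/3}$-run at level $n$ with at least $40Q$ steps.

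By Lemma \ref{l61}, this run executes (C1) from some checkpoint, within the sets $U_e$, and ends it with $|\xi_1|\le1$. Let $t$ be the revolution at which this happens. Let $\Omega$ be the set of points from which an $\omega_n^{2m}$-pseudo-orbit of the level-$n$ random maps does the same. It depends only on the checkpoint and on $(g_u)_{u>t}$. With $H$ the composition of the $n$ charts, we have shown that $\phi_t(W_{t-1})\in H(\Omega)$.

In the variables $(\xi,\omega_n^{-m/4}z)$, each letter of (C1) is $C^1$-close to a diagonal map. That map expands or preserves $\xi_1$, preserves the other offsets, and annihilates $z$. So the cone around the first axis is preserved, and (C1) expands it by at least $\omega_n^{-m}/2$. Therefore $\Omega$ meets each line parallel to the first axis in a set of diameter at most $\omega_n^{m-C}$.

By Theorem \ref{mt2}(b), \eqref{sums} and $M=10Pm$, we have $H=\Gamma\circ\Delta$. Here $\Gamma$ is $2$-bi-Lipschitz, and $\Delta$ is diagonal with first entry at most $\prod_{k<n}\omega_k^m$. By \eqref{eps}, the sections of $\Delta\Omega$ have diameter at most $\sqrt\epsilon\,\omega_n^{m/3}$.

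The vector $g_t$ is independent of $(W_{t-1},\Omega)$. By Fubini's theorem, the probability that $|g_t|\le\log\epsilon^{-1}$ and $\phi_t(W_{t-1})\in H(\Omega)$ is $O(\omega_n^{m/3}|\log\epsilon|^d)$. It remains to sum over $t\le50Q^{n+1}$ and over the checkpoints.
\end{proof}

\subsection*{Conclusion}
If $n\equiv P/4\pmod P$, let the fast plug be $\ms E_+$. If $n\equiv3P/4$, let it be $\ms E_-$. Formula \eqref{eps}, with the unperturbed scales, defines the sequences $\epsilon^-$ and $\epsilon^+$, respectively. In both cases
\[
S_n^{\rm fast}=1.001\cdot2^{n/P}S,\qquad S_{n+5}^{\rm slow}\le2^{(n+5)/P}S\le1.0004\cdot2^{n/P}S .
\]
Since $m\gg C$, in the slow plug $\gamma_k\le\omega_k^{3m/2}$ for all $k\le n+3$.

By (F2) and Theorem \ref{mt2}(c),(d), a trajectory which arrives from the fast plug starts the levels $1,\dots,n+3$ of the slow one in turn. It then performs at least one step at level $n+3$. So it stays for at least $Q^{n+3}$ revolutions, with probability tending to one.

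Let $T=Q^{n+3}/2$. Whatever the starting point in $V$, with probability tending to one the process visits the fast plug at most once before time $T$. By Lemma \ref{l72}, it spends at most $100Q^{n+1}+O(1)\le T/20$ units of time outside the slow plug. \qed

\section{Proof of Theorem \ref{mt1}}\label{s8}

Let $u_0$ be equal to $1$ on $\ms E_+$ and to $0$ on $\ms E_-$, and let $(P_t)$ be the semigroup of $X_\epsilon$. Fix $x$ in the basin of $V$.

\smallskip\noindent{\bf Step 1: Confinement.}
Since $V$ is strictly trapping, there is $c>0$ such that, from any point of $V$, the process is in $V$ throughout $[1,2]$ with probability at least $1-e^{-c/\epsilon}$. The basin of $V$ is dense. By compactness and the large deviations lower bound \cite{FW}, there is therefore $t_0$ such that $\bb P_y[X_\epsilon(t_0)\in V]\ge e^{-c/2\epsilon}$ for all $y$. Thus $p(t)=\bb P_x[X_\epsilon(t)\notin V]$ satisfies
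\[
p(t+t_0)\le(1-e^{-c/2\epsilon})\,p(t)+t_0e^{-c/\epsilon}.
\]
As $p\to0$ uniformly on some interval of length $t_0$, we get $\sup_{t\ge\epsilon^{-2}}p(t)\to0$.

\smallskip\noindent{\bf Step 2: Slow variation in time.}
We follow the proof of the zero-two law \cite{OS}. Rescale space and time by $\epsilon$. Interior Schauder estimates then give $\|P_{\epsilon+s}-P_\epsilon\|\le1$ for $s\le c\epsilon$, in the operator norm on bounded functions. So these two kernels have a common minorant $\mc K$ of mass $1/2$.

With $J=(1+P_s)/2$, we can write $P_{\epsilon+s}=\mc KJ+\mc K'$, where $\mc K'\ge0$ has mass $1/2$. Since $J$ commutes with the semigroup, induction gives $P_{n(\epsilon+s)}=\sum_k\mc K_kJ^k$, where $\mc K_k\ge0$ has mass $2^{-n}\binom nk$. As $\|J^k(1-P_s)\|=O((k+1)^{-1/2})$, we obtain $\|P_t-P_{t+s}\|=O(\sqrt{\epsilon/t})$. Consequently
\[
\|P_t-P_{t+s}\|=O(T\sqrt\epsilon\,)\qquad\text{for }t\ge\epsilon^{-2},\ 0\le s\le T,\ T\ge1 .
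\]

\smallskip\noindent{\bf Step 3: Conclusion.}
Take $\epsilon=\epsilon_k^+$ and $T=T_k^+$. By Step 2, uniformly in $t\ge\epsilon^{-2}$,
\[
u_\epsilon(t,x)=\bb E_x\Big[\frac1T\int_0^T(P_su_0)(X_\epsilon(t))\,ds\Big]+o(1).
\]
By Step 1 and Theorem \ref{mt4}, this is at least $19/20-o(1)$. The same argument applies to $1-u_0$ along $\epsilon_k^-$. \qed

\appendix
\section{The correctors}

We prove Proposition \ref{corr}. Let $\mc R=\bb Z[1/D][\lambda]$. We expand rational functions in $\lambda$ and discard terms of degree at least $30PM$. They are later multiplied by at most $\omega^{-C}$, which (ii) allows. All fields are then polynomials. The denominators which occur below are bounded independently of $D$, and we take for $D$ a common multiple of them.

Let $\iota$ be the move $\be_0$. Summing $v_\iota$ over the time gives a polynomial $Y$. Subtracting $v^{Y,0}$, we may and do assume that $v_\iota=0$.

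A \emph{block} is a word $w$ with identity value and displacement $|w|\be_0$, whose letters occupy distinct addresses with relative times in $[0,|w|)$. A concatenation of blocks is a block. We shall draw up a finite list of blocks. Let $e$ be the tuple of their errors, viewed as polynomials in $(\alpha,\xi)$. A field is \emph{observable} if it is a linear function of the coefficients of $e$, with coefficients in $\omega^{-C}\mc R$. We write $\equiv$ for equality modulo observable fields.

\begin{lemma}\label{rigid}
There are a finite list of blocks and a linear map $v\mapsto(Y,\theta)$, with coefficients in $\omega^{-C}\mc R$ and $Y$ independent of the time, such that $v\equiv v^{Y,\theta}$. For letters whose gate does not involve $\lambda$, the observable $v-v^{Y,\theta}$ has coefficients in $\bb Z[1/D]$. A listed block which contains a write contains only affine gates and no copy.
\end{lemma}

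\begin{proof}
We list the blocks as we use them. Let $u$ be a letter other than an inverse zoom or the move $-\be_0$. Let $\bar u$ be the word which undoes its gate or its change of lane. The errors of $\iota u\bar u$ and $u\iota\bar u$ differ by $v_u(\alpha+\be_0)-v_u(\alpha)$. So $v_u$ is, modulo observables, independent of the time. The block $u\bar u$ expresses the error of $\bar u$ through $v_u$. The block of moves
\[
\be_0,\quad\be_0+\be_1,\quad-\be_0,\quad\be_0+\be_1,\quad\be_0-\be_1,\quad\be_0-\be_1
\]
then shows that the error of $-\be_0$ is observable. From now on, each relation among gates and changes of lane yields a block, hence a linear congruence. In particular, the branch letter reduces to changes of lane.

\emph{Translations.} The unit translations and the two changes of lane commute. So $\nabla_iv_k\equiv\nabla_kv_i$, where $\nabla_i$ are the corresponding difference operators. Summing in one variable after another gives a polynomial $Y$ with $v_i\equiv\nabla_iY$. We subtract $v^{Y,0}$.

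\emph{Linear gates without $\lambda$.} Take such a gate $G$ with integer entries. It commutes with changes of lane. For a unit translation $t$, we have $G\circ t=t'\circ G$ with $t'$ an integer translation. So $v_G$ is congruent to a constant vector. Subtracting $v^{Y,0}$ with $Y$ constant, we make the error of the word $\xi\mapsto2\xi$ observable. As $G$ commutes with this map, $v_G\equiv v_G/2$. Hence $v_G\equiv0$.

\emph{Quadratic gates.} The same argument, now with $t'$ affine, reduces the error to a constant. The gate commutes with the diagonal map whose entry is $4$ at the target and $2$ elsewhere. So the constant is observable.

\emph{Zooms.} A zoom of $\xi_i$ commutes with changes of lane and with the doubling of each coordinate. Its error is therefore congruent to a combination of the fields $\xi_k\partial_k$. It also commutes with the translations of $\xi_k$ for $k\ne i$, which leaves $\theta_{p,i}\,\xi_i\partial_i$. The zooms of $\xi_i$ and $\xi_k$ together commute with $S_{ik}(1)$, so $\theta_{p,i}\equiv\theta_{p,k}=:\theta_p$. We subtract $v^{0,\theta}$.

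\emph{The gate $N$.} It commutes with the doubling of $\xi_k$ for $k\ge2$. Hence $v_N\equiv a\,\partial_1+\sum_{k\ge2}b_k\xi_k\partial_k$, where $a$ and $b_k$ depend only on $\xi_1$ and the lane. Commutation with $S_{31}(1)$ and with the translations of $\xi_k$, $k\ge3$, removes $a$ and these $b_k$. If $t$ is the unit translation of $\xi_2$, then $N\circ t=t\circ S_{21}(\lambda_0)\circ N$, and this removes $b_2$.

The number of successive pull-backs by $\lambda$-dependent frames in this argument is absolutely bounded, and these frames are tame. This bounds the exponent $C$. The last two assertions are clear from the list.
\end{proof}

Let $\tau$ be the shift of the time by one unit. Choose $\kappa=\omega^\ell$, with $\ell\ge100$ independent of $m$, so that the observables of Lemma \ref{rigid} have coefficients in $\kappa^{-1}\mc R$. We require the same after a tame pull-back, and after applying the map $v\mapsto(Y,\theta)$ to $\tau^cv-v$.

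\begin{lemma}\label{near}
There is an additive group $\mf X$ of integer polynomial fields with the following properties. Its rational span contains all fields of degree at most $K+1$ without mark components. It also contains fields with arbitrary mark components of that degree. For $X\in\mf X$ and a monomial $\mf n$ in $\lambda$, there is a word of gate letters with tame frames and value $\id+\kappa\mf n\,(X+O(\lambda))$. It changes the marks only through factors $S_{ik}(\pm\sigma)$.
\end{lemma}

\begin{proof}
The map $S_{kl}(\lambda_p)$ is conjugate to $S_{kl}(1)$ by a zoom. Commutators therefore give words which add $\mf n\,\xi_3^j$ to another ordinary coordinate. This yields the fields $\xi_3^j\partial_2$. Conjugating $N$ by $\xi_1\mapsto\xi_1+\lambda_0^{-1}\kappa\mf n\,\xi_3^j$, and composing with $N^{-1}$, yields $\xi_3^j\xi_2\partial_2$. For a mark $i$, a commutator with $S_{i1}(\sigma)$ yields $\xi_3^j\partial_i$.

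Let $\mf X$ be generated by the conjugates of these fields under copies and $SL_9(\bb Z)$. Copies replace $\xi_3$ by $\xi_3+n_1\xi_{10}+n_2\xi_{11}$, which provides arbitrary monomials in the marks as factors. The homogeneous fields of a given positive degree on $\bb R^9$ form two non-isomorphic irreducible $SL_9$-modules, one of which is the kernel of the divergence. The field $\xi_3^j\partial_2$ lies in this kernel and $\xi_3^{j-1}\xi_2\partial_2$ does not. Since $SL_9(\bb Z)$ is Zariski dense, the first assertion follows; compare \cite{AL}.

The conjugates of $\xi_3^j\partial_i$ have as mark component the $j$-th power of a linear form, which ranges over a Zariski dense set. This gives the second assertion.
\end{proof}

\subsection*{Probes}
Let $Z$ be the word which multiplies all ordinary offsets by $\kappa^2$, and $\bar Z$ its inverse. Add $Z\bar Z$ and $Z\iota\bar Z$ to the list. The error of $Z\iota^n\bar Z$ is an integer combination of time shifts of their errors. Let $\mc H$ be the module of $\bb Z[1/D]$-linear maps from tuples $e$, regarded as independent polynomials of bounded degree, to $K$-jets of fields at $\xi=0$. The shift $\tau$ acts on $\mc H$, and $\tau-1$ is nilpotent.

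A \emph{probe} is the following block. Apply a linear map $F$ of the ordinary offsets which does not involve $\lambda$, then $Z$, then possibly a copy $S_{1i}(1)$. Translate the offset and the lane by a point of a fixed large grid. Execute a listed block, and undo the preceding operations.

By Lemma \ref{rigid}, the error of a probe started at $\alpha$ is $\kappa^{-2}\psi(e)$ plus terms with coefficients in $\mc R$. The field $\psi(e)$ has only ordinary components and depends only on the marks $\eta=(\xi_{10},\xi_{11})$. Let $\mc P$ be the $\bb Z[1/D][\tau]$-module generated by these $\psi$. We also allow a string of letters $\iota$ in place of the listed block, which lets us subtract the errors of the surrounding letters.

Varying $F$, we see that $\mc P$ contains the fields $\varphi\,\partial_k$ for all ordinary $k$, where $\varphi$ is one of
\[
e_{l}(\alpha',p+\eta)\quad(l\text{ ordinary}),\qquad(e_{1}-e_{i})(\alpha',p+\eta+\xi_i\partial_1)\quad(i\text{ a mark}).
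\]
Here $e_l$ is a component of the error of a listed block, and $(\alpha',p)$ ranges over a grid. By Lagrange interpolation,
\begin{equation}\label{span}
\text{these $\varphi$ generate, over $\bb Z[1/D][\eta]$, every coefficient of $e$.}
\end{equation}

A corrector will be a block followed by a \emph{return}: $k_0$ moves $\be_0-\be_1$, then moves $-\be_0$ back to the initial time. We take $k_0$ larger than all changes of lane possible within probes. Let $E_n$ be the error of the return started at $\alpha+n\be_0$. Then $E_{n+1}-E_n=g(\tau^ne)$ for an observable $g$. Put
\[
\mc M=\kappa^{-2}\mc P\oplus\kappa^{-1}\mc H[\lambda],
\]
truncated as agreed. We say that a block $w$ \emph{realises} $\Phi\in\mc M$ if the $K$-jet of $E_w+\sum_{c<|w|}g(\tau^ce)$ is $\Phi(e)$ for all $v$. If $w,w'$ realise $\Phi,\Phi'$, then $ww'$ realises $\Phi+\tau^{|w|}\Phi'$.

\begin{lemma}\label{all}
Every $\Phi\in\mc M$ is realised by a block made of probes, letters $\iota$ and words from Lemma \ref{near}.
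\end{lemma}

\begin{proof}
We use a finite filtration $\mc M=\mc M_0\supset\mc M_1\supset\cdots\supset0$. Modulo $(\tau-1)\mc M$, we first remove the summand $\kappa^{-2}\mc P$, and then the terms $\kappa^{-1}\mf n\mc H$ in order of increasing degree of $\mf n$. The remaining terms of the filtration are $(\tau-1)^k\mc M$, $k\ge1$.

The shift acts trivially on each quotient $\mc M_i/\mc M_{i+1}$. So the realisable elements of $\mc M_i$ project to a subsemigroup $\mc S_i$ of the quotient. We prove by induction that $\mc S_i$ is the whole quotient. This implies the lemma. At each stage it also shows that any block can be extended to one which realises an element of $\mc M_i$.

We use one elementary fact. The quotients have finite rank. So if the positive cone generated by $\mc S_i$ is the whole rational vector space, then $\mc S_i$ is a group.

\emph{The first quotient.} It is generated as a semigroup by the probes, since $F$ may be multiplied by $\pm D^n$, $n\in\bb Z$.

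\emph{The quotients of given degree.} Let $b$ be a probe with leading term $\psi$, and $\bar b$ one with leading term $-\psi$. Let $a$ be the word of Lemma \ref{near} for $(X,\mf n)$, and $\bar a$ its inverse.

Apply Lemma \ref{rigid} to $\tau^cv$. The error of $a$ at time $c$ is $\Phi_a(\tau^ce)$, with $\Phi_a$ fixed, plus a trivial error. The trivial part of $v$ contributes nothing to a block. That of $\tau^cv-v$ has coefficients in $\kappa^{-1}\mc R$, and the value of $a$ is $\id+O(\kappa\mf n)$. So its contribution is divisible by $\mf n$, and lies in $\mc M_{i+1}$. The same applies to $\bar a$.

Let $o$ extend $ab\bar a\bar b$ to a block which realises an element of $\mc M_i$. Modulo $\mc M_{i+1}$, pull-back by $a^n$ changes only the leading term of a probe, to which it adds $n\kappa^{-1}\mf n[X,\psi]$. Hence $a^nb^n\bar a^n\bar b^no^n$ gives the element
\[
n^2\,\kappa^{-1}\mf n\,[X,\psi]+n\,\psi'\in\mc S_i ,
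\]
with $\psi'$ independent of $n$.

Now $[X,\varphi\,\partial_k]=(X\varphi)\,\partial_k-\varphi\,\partial_kX$, and $X\varphi=0$ if $X$ has no mark components. By Lemma \ref{near} and \eqref{span}, these brackets generate first all elements of $\mc H$ without mark components, and then all of $\mc H$. Letting $n\to\infty$, we see that $\mc S_i$ is a group. Comparing $n=1$ and $n=2$, it contains $2\kappa^{-1}\mf n[X,\psi]$. Since $\psi$ may be divided by powers of $D$, it is the whole quotient.

\emph{The quotients $(\tau-1)^k\mc M/(\tau-1)^{k+1}\mc M$, $k\ge1$.} Let $\Psi\in(\tau-1)^{k-1}\mc M$. By induction, there are blocks $u,w$ which realise $\Psi$ and $-\Psi$ modulo $(\tau-1)^k\mc M$. Then $u^nw^n$ gives
\[
-\tfrac12n^2(|u|+|w|)\,(\tau-1)\Psi+O(n)\in\mc S_i .
\]
So $\mc S_i$ is a group. Extend $u\iota w$ and $uw\iota$ by the same block to obtain two elements of $\mc S_i$. Their difference is $\pm(\tau-1)\Psi$.
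\end{proof}

\begin{proof}[Proof of Proposition \ref{corr}]
The field $-E_0(\bar v)-\sum_i\varepsilon_ih_i^*\bar v_{u_i}(\alpha_i)$ is observable, with coefficients in $\kappa^{-1}\mc R$. Realise its $K$-jet by a block $w$ and append the return. This gives (i) and (ii).

The length is $2k_0+2\,\mathrm{size}(w)$, where the size is the mean of $|w|$ and the number of letters of $w$. The size is an additive integer, equal to $1$ for $\iota$. Padding with $\iota$, the proof of Lemma \ref{all} also works among blocks whose size is a multiple of a given integer. Take a non-empty block $o$ which realises $0$. Then take $o'$, of size a multiple of that of $o$, such that $\iota o'$ realises $0$. The sizes of $o$ and $\iota o'$ are coprime. Appending copies of them gives every large even length.

Each frame is a composition of maps without $\lambda$, maps close to the identity, at most two partial products of $Z$, and a tame map. This gives (iii).

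For (iv), note that the marks change only in three places. In a factor $S_{ik}(\pm\sigma)$, they change by $O(\sigma\omega^{-1}+\omega^{-C}\delta)$, apart from kicks. The translations in a probe cancel in pairs. There remain the listed blocks. If such a block has no write, each mark undergoes increasing affine maps whose composition is the identity. If it has a write, it is affine and has no copy, so kicks do not reach the ordinary offsets. In both cases the block adds to each mark a positive combination of kicks, and $O(\omega^{-C}\delta)$.
\end{proof}

\end{document}
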